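\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Almost linear encoding of algebraic geometry codes]
{Almost Linear Encoding of Algebraic Geometry Codes on Arbitrary Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{94B27, 14G50, 14Q05, 68Q25, 68W30.}

\keywords{Algebraic geometry codes; encoding complexity; linear circuits; Riemann--Roch spaces; Cartier operator}

\begin{abstract}
Let $C$ be an algebraic geometry code of length $n$, defined by a divisor $G$ on a curve of genus $g$ over a fixed finite field, with $2g-2<\deg G<n$. A generator matrix encodes $C$ in $O(n^2)$ operations. Exponents below $2$ have been obtained for special curves, such as certain plane curves, abelian covers and the Garcia--Stichtenoth towers. We prove that $n\exp(O(\sqrt{\log n\log\log n}))$ operations suffice for every curve, every set of evaluation points and every such divisor, after a precomputation that takes expected polynomial time. The same bound holds for computing syndromes. More generally, the cost is $n^{1+o(1)}$ over any field $\F_q$ of characteristic $p$ with $p\log q=n^{o(1)}$.
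\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a curve of genus $g$ over a finite field $\F_q$ of characteristic $p$. All curves in this paper are smooth, projective and geometrically irreducible. For a divisor $G$ on $X$, let $L(G)$ be the space consisting of $0$ and the rational functions $f$ with $(f)+G\geq 0$, and let $\ell(G)$ be its dimension. Suppose that $D=P_1+\cdots+P_n$ is a sum of distinct rational points outside the support of $G$. Goppa's construction \cite{Goppa} attaches to these data the algebraic geometry code
\begin{align*}
 C(D,G):=\{(f(P_1),\ldots,f(P_n)): f\in L(G)\}\subseteq \F_q^n.
\end{align*}
For example, the projective line gives the Reed--Solomon codes. In the standard range
\begin{equation}\label{eq-range}
 2g-2<\deg G<n,
\end{equation}
the code has dimension $\deg G+1-g$ and minimum distance at least $n-\deg G$ (see \cite[Chapter 2]{Stichtenoth}).

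The quality of these codes is governed by the constant
\begin{align*}
 A(q):=\limsup_{g(X)\to\infty}\frac{\#X(\F_q)}{g(X)}.
\end{align*}
Indeed, there are arbitrarily long codes whose rate $R$ and relative distance $\delta$ satisfy
\begin{equation}\label{eq-TVZ}
 R+\delta\geq 1-\frac{1}{A(q)}-o(1).
\end{equation}
Ihara \cite{Ihara} and Tsfasman, Vl\u{a}du\c{t} and Zink \cite{TVZ} showed that $A(q)\geq\sqrt q-1$ for square $q$. For squares $q\geq 49$, the bound \eqref{eq-TVZ} then exceeds the Gilbert--Varshamov bound on an interval of rates \cite{TVZ}. Garcia and Stichtenoth \cite{GS} found explicit towers of curves with this many points, and Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS} constructed good towers over all nonprime finite fields.

Our subject is the cost of encoding. A \emph{linear circuit} over a field is a sequence of steps, each of which forms $\alpha u+\beta v$, where $\alpha,\beta$ are constants and $u,v$ are inputs or results of earlier steps. Some of these quantities are designated as outputs, and the \emph{size} is the number of steps. An \emph{encoder} for a linear code $C\subseteq\F_q^n$ is a linear circuit over $\F_q$ that computes an isomorphism $\F_q^{\dim C}\to C$. A generator matrix gives an encoder of size $O(n^2)$, whereas fast polynomial arithmetic gives size $n(\log n)^{O(1)}$ for Reed--Solomon codes. The problem is to decide whether codes on curves of large genus can be encoded about as quickly as Reed--Solomon codes.

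Progress on this problem has come from curves with special equations or many automorphisms. In 2001, Shum, Aleshnikov, Kumar, Stichtenoth and Deolalikar \cite{Shum} computed generator matrices for a Garcia--Stichtenoth tower in nearly cubic time, after which encoding is quadratic. Narayanan and Weidner \cite{NW} were the first to encode codes above the Gilbert--Varshamov bound with an exponent below $2$. Their codes come from the same tower and are encoded in $O(n^{\omega/2})$ operations, where $\omega$ is the exponent of matrix multiplication. The price is that the term $1/A(q)$ in \eqref{eq-TVZ} is roughly doubled, and a further loss in this term brings the exponent closer to $1$.

Beelen, Rosenkilde and Solomatov \cite{BRS} gave quasi-linear encoders for one-point codes on suitable $C_{ab}$ curves, including the Hermitian curves. Couveignes and Gasnier \cite{CG} used unramified abelian covers to construct good codes with quasi-linear encoders. Li, Liu, Ma, Wan and Xing \cite{LLMWX} reached $O(n\log n)$ operations for a class of curves built from Kummer and Artin--Schreier covers. Very recently, the preprint \cite{Two} gave fast encoders for codes from the Garcia--Stichtenoth towers, including codes that attain \eqref{eq-TVZ}.

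A general curve has none of the structure used in these works. As far as we know, no bound $O(n^{2-\varepsilon})$ has been established for arbitrary curves, even over a fixed field. We show that the exponent is in fact $1$.

\begin{theorem}\label{thm-main}
Let $X$, $D$ and $G$ be as above, with $n\geq 3$ and $\deg G\geq 2g-1$, and put $N=n+2g$. Then $C(D,G)$ has an encoder of size at most
\begin{equation}\label{eq-main}
 N\exp\Big(c\sqrt{\log N\cdot\log\big(p\log (qN)\big)}\Big),
\end{equation}
where $c$ is an absolute constant. Such an encoder can be constructed from $X$, $D$ and $G$ by a Las Vegas algorithm in expected polynomial time.
\end{theorem}

In the range \eqref{eq-range} we have $N\leq 2n$. The size is therefore $n^{1+o(1)}$ whenever $p\log q=n^{o(1)}$, and it is $n\exp(O(\sqrt{\log n\log\log n}))$ for fixed $q$. The theorem does not improve the quasi-linear bounds known for special curves. It also leaves open the cases of large characteristic and of divisors of degree less than $2g-1$.

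We record two consequences.

\begin{cor}\label{cor-syndrome}
If $n\geq 3$ and $\deg G<n$, then $C(D,G)$ has a parity-check matrix that is computed by a linear circuit of size at most \eqref{eq-main}, for a suitable absolute constant $c$.
\end{cor}

\begin{cor}\label{cor-Ihara}
Fix a prime power $q$ and a real number $R$ with $1/A(q)<R<1-1/A(q)$. There are linear codes over $\F_q$ of length $n\to\infty$ and rate tending to $R$ that satisfy \eqref{eq-TVZ} and have encoders and parity-check circuits of size $n\exp(O(\sqrt{\log n\log\log n}))$.
\end{cor}

Corollary~\ref{cor-Ihara} does not require $q$ to be a square, and it needs no information about the curves that approach $A(q)$.

Let us describe the idea of the proof. We work with spaces spanned by functions $hx_1^{e_1}\cdots x_m^{e_m}$ with $0\leq e_i<d$, which we call boxes. An element of a box can be evaluated quickly at many points. We add to $G$ a large sum $Z$ of auxiliary points and show by a rank argument that $L(G+Z)$ is a sum of few boxes. To project from $L(G+Z)$ onto $L(G)$, we need functions in $L(G+Z)$ with prescribed principal parts along $Z$. These play the part of Faber polynomials. A box can match any principal parts, but its elements have far too many poles elsewhere. We remove the surplus with the Cartier operator, which divides pole orders by about $p$ and acts bijectively on the residues at simple poles. It has to be applied $O(\log N)$ times. The residue theorem shows that each application is essentially the transpose of an evaluation of boxes, so that it is also fast.

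Section~\ref{sec-pre} fixes the notation and treats evaluation and interpolation in boxes. Section~\ref{sec-encoder} carries out the three steps just described and then proves Theorem~\ref{thm-main} and its corollaries.

\section{Preliminaries}\label{sec-pre}

All implied constants are absolute from now on. We say that a matrix, or a linear map between coordinate spaces, has \emph{cost} at most $t$ if a linear circuit of size at most $t$ computes it. For a matrix or vector $H$ over a finite field of characteristic $p$ and for $i\in\mathbb Z$, we write $H^{(p^i)}$ for the result of raising each entry to the power $p^i$. We need three standard facts.
\begin{enumerate}
\item[(F1)] The matrices $H$ and $H^{(p^i)}$ have the same cost. To see this, raise every constant in a circuit to the power $p^i$.
\item[(F2)] If an $a\times b$ matrix has cost at most $t$, then its transpose has cost $O(t+a+b)$. This is the transposition principle \cite[Theorem 13.20]{BCS}.
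\item[(F3)] Fix $N\geq 3$ distinct nodes. The map from the values of a polynomial of degree less than $N$ at these nodes to its coefficients has cost $O(N\log^3N)$ (see \cite[Chapter 10]{GG}).
\end{enumerate}

Until Section~\ref{sec-proof}, $X$ is a curve of genus $g$ over a finite field $k$ of characteristic $p$. Eventually $k$ will be an extension of $\F_q$. We fix integers $N\geq\max\{2g,3\}$ and $m,d\geq 2$, and a subfield $k_0\subseteq k$. Put $\lambda=md$ and $s=[k:k_0]$. We assume that
\begin{equation}\label{eq-assume}
 d^m\geq 2\lambda N,\quad |k|\geq 2\lambda N,\quad |k_0|\geq s\lambda,\quad \#X(k)\geq 20p\lambda^2N.
\end{equation}
Costs will be measured in terms of
\begin{equation}\label{eq-T}
 T:=\lambda|k_0|^m+N\log^3N+ps\lambda^3N.
\end{equation}
We identify a set of rational points with the divisor given by their sum. A set of exactly $N$ rational points is called a \emph{block}.

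Choose a local parameter $t_P$ at each $P\in X(k)$. Let $A$ be a divisor whose coefficient at $P$ is $a$. The \emph{value of $f\in L(A)$ at $P$ relative to $A$} is
\begin{align*}
 f[P]:=(t_P^{a}f)(P).
\end{align*}
It vanishes exactly when $f\in L(A-P)$, and it equals $f(P)$ if $a=0$. For $S\subseteq X(k)$ we put $f[S]=(f[P])_{P\in S}$.

For an effective divisor $Z$, let $\OO_Z=\OO_X/\OO_X(-Z)$, regarded as a $k$-algebra of dimension $\deg Z$. The quotient $\OO_X(A)/\OO_X(A-Z)$ is a free $\OO_Z$-module of rank one. By the Riemann--Roch theorem,
\begin{equation}\label{eq-RR}
 L(A)\longrightarrow \OO_X(A)/\OO_X(A-Z)\ \text{ is onto if }\deg(A-Z)\geq 2g-1.
\end{equation}

Let $\Omega(A)$ be the space consisting of $0$ and the rational differentials $\eta$ with $(\eta)+A\geq0$. The value $\eta[P]$ of $\eta\in\Omega(A)$ relative to $A$ is the coefficient of $t_P^{-a}\,dt_P$. Fix a nonzero differential $\omega_0$ with divisor $W$, so that $\deg W=2g-2$. We have an isomorphism
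\begin{equation}\label{eq-L-Omega}
 L(W+A)\longrightarrow\Omega(A),\quad f\longmapsto f\omega_0,
\end{equation}
which multiplies the value at each rational point by a nonzero constant.

We next recall the Cartier operator $\Car$ (see, e.g., \cite{Couvreur,Serre}). It is an additive operator on rational differentials and satisfies $\Car(u^p\eta)=u\,\Car\eta$ for every rational function $u$. If $\eta$ is regular at a closed point, then so is $\Car\eta$. These two properties give
\begin{equation}\label{eq-Cartier-div}
 \Car\,\Omega(pB)\subseteq\Omega(B)
\end{equation}
for every divisor $B$. At a rational point with local parameter $t$ we have
\begin{equation}\label{eq-Cartier-local}
 \Car\Big(\sum_i c_it^i\,dt\Big)=\sum_i c_{pi+p-1}^{1/p}\,t^i\,dt.
\end{equation}

Finally, let $\mathcal P$ be the space of polynomials over $k$ in $m$ variables that have degree less than $d$ in each variable. We represent them by their $d^m$ coefficients. A \emph{box} is a space of the form
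\begin{align*}
 M=\{h\,\Phi(x_1,\ldots,x_m):\Phi\in\mathcal P\},
\end{align*}
where $h,x_1,\ldots,x_m$ are fixed rational functions on $X$. We call $x_1,\ldots,x_m$ its \emph{variables}. The product of a box and a rational function is a box with the same variables.

The proof of our first lemma restricts a polynomial to curves defined over a subfield. This method is due to Bhargava, Ghosh, Kumar and Mohapatra \cite{BGKM}.

\begin{lemma}\label{lem-eval}
Let $M\subseteq L(A)$ be a box as above. Let $S$ be a set of at most $7p\lambda^2N$ rational points at which its variables are regular. Then the map
\begin{align*}
 \Phi\longmapsto \big(h\,\Phi(x_1,\ldots,x_m)\big)[S]
\end{align*}
has cost $O(T)$.
\end{lemma}

\begin{proof}
We first tabulate $\Phi$ on $k_0^m$ by substituting for one variable at a time. Since $d\leq |k_0|$, each of the $m$ stages produces at most $|k_0|^m$ quantities, and each of them is a linear combination of $d$ earlier ones. The table thus costs at most $\lambda|k_0|^m$.

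Write $k=k_0(\theta)$ and let $P\in S$. There are $a_1,\ldots,a_m\in k_0[y]$ of degree less than $s$ with $x_i(P)=a_i(\theta)$. The polynomial $\Phi(a_1(y),\ldots,a_m(y))$ has degree less than $s\lambda\leq|k_0|$. By Lagrange interpolation, its value at $\theta$ is a fixed linear combination of its values at $s\lambda$ elements of $k_0$, and these appear in the table. Since $h\in L(A)$, the required value at $P$ is
\begin{align*}
 h[P]\,\Phi(x_1(P),\ldots,x_m(P)).
\end{align*}
Hence each point needs $O(s\lambda)$ further steps, and the total is $O(T)$.
\end{proof}

The next lemma uses the inverse Kronecker substitution, as in the work of Kedlaya and Umans \cite{KU} on modular composition.

\begin{lemma}\label{lem-box}
Let $Z$ be an effective divisor of degree $z$, where $N\leq z\leq 2\lambda N$, and let $Q_\infty$ be a rational point outside its support. If $\deg A\geq 2\lambda z$, then there is a box $M\subseteq L(A)$ whose variables are regular away from $Q_\infty$ and which satisfies
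\begin{align*}
 M+L(A-Z)=L(A),\quad \dim M\geq z.
\end{align*}
\end{lemma}

\begin{proof}
We begin by finding a generator of the $k$-algebra $\OO_Z$. Write $Z=\sum e_PP$, so that
\begin{align*}
 \OO_Z\cong\prod_P k(P)[t]/(t^{e_P}).
\end{align*}
If $\alpha$ generates the extension of $k$ of degree $r$, then so does $\alpha+a$ for each $a\in k$. These elements have at least $|k|/r$ different minimal polynomials, while $Z$ contains at most $z/r\leq|k|/r$ closed points of degree $r$. We may therefore choose generators $\alpha_P$ of the fields $k(P)$ whose minimal polynomials $\pi_P$ are pairwise distinct. Put $\tau=(\alpha_P+t)_P$. As $\pi_P'(\alpha_P)\neq0$, the minimal polynomial of $\tau$ is $\prod\pi_P^{e_P}$, which has degree $z$. Thus $1,\tau,\ldots,\tau^{z-1}$ is a basis of $\OO_Z$.

Since $z\geq 2g$, \eqref{eq-RR} provides functions $x_i\in L(2zQ_\infty)$ whose images in $\OO_Z$ are $\tau^{d^{i-1}}$, for $1\leq i\leq m$. The divisor
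\begin{align*}
 A_1=A-2m(d-1)zQ_\infty
\end{align*}
has degree at least $2mz$ and agrees with $A$ on the support of $Z$. By \eqref{eq-RR} again, some $h\in L(A_1)$ generates the $\OO_Z$-module $\OO_X(A)/\OO_X(A-Z)$.

The box $M$ defined by $h,x_1,\ldots,x_m$ lies in $L(A)$. Expansion of exponents in base $d$ shows that its monomials map to the elements $h\tau^e$ with $0\leq e<d^m$. Since $d^m\geq z$, the box maps onto $\OO_X(A)/\OO_X(A-Z)$. Both assertions follow.
\end{proof}

When $Z$ is a block, the interpolation in Lemma~\ref{lem-box} can be carried out quickly.

\begin{lemma}\label{lem-interp}
Let $Y$ be a block, let $S$ be a set of at most $7p\lambda^2N$ rational points, and suppose that $\deg A\geq 2\lambda N$. There is a linear map $I:k^Y\to L(A)$ such that $I(c)[Y]=c$ for all $c\in k^Y$, and such that $c\mapsto I(c)[S]$ has cost $O(T)$.
\end{lemma}

\begin{proof}
By \eqref{eq-assume} there is a rational point $Q_\infty\notin Y\cup S$. Apply the construction of Lemma~\ref{lem-box} with $Z=Y$. The coordinates $\tau_P$ of $\tau\in\OO_Y=k^Y$ are distinct, and $h[P]\neq0$ for $P\in Y$. Given $c$, let $\phi$ be the polynomial of degree less than $N$ with $\phi(\tau_P)=c_P/h[P]$ for all $P\in Y$. Relabeling its coefficients gives the unique $\Phi\in\mathcal P$ with
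\begin{align*}
 \Phi(y,y^d,\ldots,y^{d^{m-1}})=\phi(y).
\end{align*}
Then $I(c)=h\,\Phi(x_1,\ldots,x_m)$ has the required values on $Y$. The bound on the cost follows from (F3) and Lemma~\ref{lem-eval}.
\end{proof}

\section{Construction of the encoder}\label{sec-encoder}

\subsection{Riemann--Roch spaces of large degree}

Lemma~\ref{lem-box} produces a box that covers a quotient of $L(A)$. We now cover the whole space. The perturbation step below is the one behind Flanders's theorem on spaces of matrices of bounded rank \cite{Flanders}. Its use here is a linear analogue of Ruzsa's covering lemma from additive combinatorics.

\begin{prop}\label{prop-cover}
Let $\deg A\geq 4\lambda^2N$, and let $S$ be a set of at most $7p\lambda^2N$ rational points. Then $L(A)$ is a sum of at most $\ell(A)/N+2$ boxes whose variables are regular on $S$.
\end{prop}

\begin{proof}
Choose a rational point $Q_\infty\notin S$ and put $A_0=2\lambda NQ_\infty$. Lemma~\ref{lem-box}, applied to a block that does not contain $Q_\infty$, gives a box $M\subseteq L(A_0)$ with $\dim M\geq N$ whose variables are regular on $S$. For every $h\in L(A-A_0)$, the space $hM$ is a box in $L(A)$.

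Let $U$ be any subspace of $L(A)$, and put
\begin{align*}
 r(h)=\dim\big((U+hM)/U\big),\quad h\in L(A-A_0).
\end{align*}
We claim that some $h$ satisfies one of the following two conditions:
\begin{enumerate}
\item[(a)] $r(h)\geq N$;
\item[(b)] $fL(A-A_0)\subseteq U+hM$ for some nonzero $f\in M$.
\end{enumerate}
It is enough to show that $r(h)$ can be increased whenever both conditions fail.

Suppose then that they fail for $h$, and write $r=r(h)$. As $r<N\leq\dim M$, there is a nonzero $f\in M$ with $hf\in U$. As (b) fails, there is $h'\in L(A-A_0)$ with $h'f\notin U+hM$. Choose $f_1,\ldots,f_r\in M$ so that $hf_1,\ldots,hf_r$ form a basis of $(U+hM)/U$. For $a\in k$ consider the elements
\begin{equation}\label{eq-vectors}
 (h+ah')f_1,\ \ldots,\ (h+ah')f_r,\ h'f
\end{equation}
of $L(A)/U$. They are linearly independent when $a=0$. Hence some minor of order $r+1$ of their coordinate matrix is a nonzero polynomial in $a$ of degree at most $r$. Since $|k|>r+1$, the elements \eqref{eq-vectors} are also independent for some $a\neq0$. Moreover, $(h+ah')f\equiv ah'f\pmod U$. It follows that $r(h+ah')\geq r+1$, which proves the claim.

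We start with $U=0$ and replace $U$ by $U+hM$, with $h$ given by the claim, until (b) has occurred. Case (a) can occur at most $\ell(A)/N$ times. We thus obtain a sum $U$ of at most $\ell(A)/N+1$ boxes and a nonzero $f\in M$ such that
\begin{align*}
 U\supseteq fL(A-A_0)=L(A-Z_f),\quad\text{where } Z_f=A_0+(f).
\end{align*}
The divisor $Z_f$ is effective of degree $2\lambda N$. By \eqref{eq-assume}, some rational point lies neither in $S$ nor in the support of $Z_f$. Since $\deg A\geq2\lambda\deg Z_f$, Lemma~\ref{lem-box} gives a box $M'\subseteq L(A)$, with variables regular on $S$, such that $M'+L(A-Z_f)=L(A)$. Therefore $L(A)=U+M'$.
\end{proof}

\subsection{A circuit for the Cartier operator}

We represent a differential by its values at many points, as in Khuri-Makdisi's algorithms for Jacobians \cite{KM}. By \eqref{eq-Cartier-local}, the value of $\Car\eta$ at a point depends on a higher coefficient of $\eta$ there. The next proposition recovers that coefficient from values at other points.

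\begin{prop}\label{prop-Cartier}
Let $\deg B\leq 3\lambda N$. Let $S$ and $S'$ be disjoint sets of rational points, where $|S|=7p\lambda N$ and $S'$ is a disjoint union of at most $7p\lambda$ blocks. There is a matrix $H$ of cost $O(p\lambda T)$ such that
\begin{equation}\label{eq-H}
 (\Car\eta)[S']^{(p)}=H\,\eta[S]\quad\text{for all }\eta\in\Omega(pB).
\end{equation}
Here the values of $\eta$ are relative to $pB$, and those of $\Car\eta$ are relative to $B$.
\end{prop}

\begin{proof}
It suffices to treat a single block $Y\subseteq S'$ at cost $O(T)$. Choose a rational point $Q_\infty\notin S\cup Y$ and put $A_0=2\lambda NQ_\infty$. Apply Lemma~\ref{lem-interp} to the divisor $A_0+Y$, and let $u_P$ be the image of the unit vector indexed by $P\in Y$. Then $u_P\in L(A_0+P)$, and $u_P-t_P^{-1}$ is regular at $P$. The matrix
\begin{align*}
 J=\big(u_P(Q)\big)_{Q\in S,\ P\in Y}
\end{align*}
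has cost $O(T)$.

Let $b_P$ be the coefficient of $B$ at $P$, and put $V=S-pA_0-pB$. The coefficient of $V$ at $P\in Y$ is $-pb_P$, and
\begin{align*}
 \deg(V-pY)\geq 7p\lambda N-2p\lambda N-3p\lambda N-pN\geq 2g.
\end{align*}
By \eqref{eq-RR} there is a function $v\in L(V)$ with
\begin{equation}\label{eq-v}
 t_P^{-pb_P}v\equiv 1\pmod{t_P^{\,p}}\quad\text{for every }P\in Y.
\end{equation}
Note that $J$ and $v$ do not depend on $\eta$.

Now let $\eta\in\Omega(pB)$ and $P\in Y$, and expand
\begin{align*}
 \eta=t_P^{-pb_P}\sum_{i\geq0}c_it_P^i\,dt_P.
\end{align*}
Formula \eqref{eq-Cartier-local} gives $(\Car\eta)[P]^p=c_{p-1}$. On the other hand, $u_P^p-t_P^{-p}$ is regular at $P$, because the characteristic is $p$. Together with \eqref{eq-v}, this shows that
\begin{align*}
 \res_P(u_P^p\,v\,\eta)=c_{p-1}.
\end{align*}
The differential $u_P^p\,v\,\eta$ belongs to $\Omega(S+pP)$. Its residue at $Q\in S$ is $u_P(Q)^p\,v[Q]\,\eta[Q]$, where $v[Q]$ is relative to $V$. The residue theorem now yields
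\begin{equation}\label{eq-residue}
 (\Car\eta)[P]^p=-\sum_{Q\in S}u_P(Q)^p\,v[Q]\,\eta[Q],\quad P\in Y.
\end{equation}
The right side is obtained from $\eta[S]$ by applying a diagonal matrix and then the transpose of $J^{(p)}$. By (F1) and (F2), it has cost $O(T+|S|+N)=O(T)$.
\end{proof}

\subsection{Functions with prescribed poles}

We can now relax the condition $\deg A\geq 2\lambda N$ of Lemma~\ref{lem-interp} to the condition in the Riemann--Roch theorem. The contraction of poles by the iterates of $\Car$ is familiar from the geometric proof of Christol's theorem (see Bridy \cite{Bridy}).

\begin{prop}\label{prop-poles}
Let $2g-1\leq\deg G\leq N+2g-2$, and let $Y$ and $S_0$ be disjoint blocks. There is a linear map $F_Y:k^Y\to L(G+Y)$ such that $F_Y(c)[Y]=c$ for all $c\in k^Y$, and such that $c\mapsto F_Y(c)[S_0]$ has cost $O(p\lambda T\log(\lambda N))$.
\end{prop}

\begin{proof}
Put $E=G-W$, so that $1\leq\deg E\leq N$. In view of \eqref{eq-L-Omega}, we may construct a map to $\Omega(E+Y)$ instead.

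Let $j$ be the least positive integer with $p^j\deg E\geq2\lambda N$. Then $j=O(\log(\lambda N))$. For $0\leq i\leq j$ put $B_i=p^iE+Y$. We have
\begin{equation}\label{eq-degrees}
 \deg(W+B_j)\geq2\lambda N,\quad\text{and}\quad \deg B_i\leq3\lambda N\ \text{ for }i<j.
\end{equation}
By \eqref{eq-assume} we can choose two disjoint sets of $7p\lambda N$ rational points outside $Y\cup S_0$. Let $S_1,\ldots,S_j$ be these two sets taken alternately.

Given $c\in k^Y$, we use Lemma~\ref{lem-interp} and \eqref{eq-L-Omega} to obtain $\eta_j\in\Omega(B_j)$, depending linearly on $c^{(p^j)}$, such that
\begin{equation}\label{eq-start}
 \eta_j[Y]=c^{(p^j)},\quad \eta_j[S_j]=H_{j+1}\,c^{(p^j)}.
\end{equation}
Here $H_{j+1}$ is a fixed matrix of cost $O(T)$. Define $\eta_{i-1}=\Car\eta_i$ for $i=j,\ldots,1$. Since $B_i\leq pB_{i-1}$, induction and \eqref{eq-Cartier-div} give $\eta_i\in\Omega(B_i)$ for every $i$.

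Let $P\in Y$, and let $e$ be the coefficient of $E$ at $P$. The value $\eta_i[P]$ relative to $B_i$ is the coefficient of $t_P^{-p^ie-1}\,dt_P$. By \eqref{eq-Cartier-local} we have $\eta_{i-1}[P]^p=\eta_i[P]$. Hence $\eta_0[Y]=c$. Furthermore, the map $c\mapsto\eta_0$ is $k$-linear, since $\Car^j(a^{p^j}\eta)=a\,\Car^j\eta$ for $a\in k$.

It remains to compute $\eta_0[S_0]$. The divisors $B_i$ and $pB_{i-1}$ agree outside $Y$, so they define the same values on $S_i$. By \eqref{eq-degrees}, Proposition~\ref{prop-Cartier} applies with $B=B_{i-1}$, $S=S_i$ and $S'=S_{i-1}$. It gives matrices $H_i$ of cost $O(p\lambda T)$ with
\begin{align*}
 \eta_{i-1}[S_{i-1}]^{(p)}=H_i\,\eta_i[S_i],\quad 1\leq i\leq j.
\end{align*}
Taking roots and using \eqref{eq-start}, we find that
\begin{align*}
 \eta_0[S_0]=H_1^{(p^{-1})}H_2^{(p^{-2})}\cdots H_j^{(p^{-j})}H_{j+1}^{(p^{-j})}\,c.
\end{align*}
By (F1), this product has cost $O(jp\lambda T)$.
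\end{proof}

\subsection{Upper bounds for the cost of encoding}\label{sec-proof}

We return to the notation of the introduction. For the last assertion of Theorem~\ref{thm-main}, we assume that $X$ is given by a plane model, possibly singular, and that divisors are given as lists of closed points with multiplicities. The \emph{height} of $\sum a_PP$ is $\sum|a_P|\deg P$. Polynomial time means polynomial in $\log q$, the degree of the model, the heights of $D$ and $G$, and the length of the input.

We use the following standard algorithms (see Hess \cite{Hess} and Diem \cite{Diem}). Bases of Riemann--Roch spaces, divisors of functions and differentials, and local expansions can be computed in expected time polynomial in the sizes of the data, the heights of the divisors and the required precision.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
If $\deg G\geq n+2g-1$, then $C(D,G)=\F_q^n$ by \eqref{eq-RR}, and there is nothing to prove. So we assume that $\deg G\leq N-2$. Put
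\begin{align*}
 \Lambda=\log\big(p\log(qN)\big),\quad \Delta=\sqrt{\Lambda\log N}.
\end{align*}
If $\Lambda>\log N$, then $Ne^{\Delta}\geq N^2$, and a generator matrix suffices. We may therefore assume that $1\leq\Lambda\leq\Delta\leq\log N$.

We first choose the parameters of Section~\ref{sec-pre}. Let
\begin{align*}
 m=1+\Big\lceil\frac{\log N}{\Delta}\Big\rceil,\quad d=\big\lceil(2mN)^{1/(m-1)}\big\rceil,\quad \lambda=md.
\end{align*}
Then $m,d\geq2$, and
\begin{equation}\label{eq-parameters}
 m\leq 3\Delta/\Lambda,\quad \log\lambda=O(\Delta),\quad 2\lambda N\leq d^m\leq2^m\lambda N.
\end{equation}
Let $k_1$ be the smallest extension of $\F_q$ with at least $40p\lambda^2N^2$ elements, and put $s_1=[k_1:\F_p]$. Thus $s_1=O(\log(qN))$. Let $k_0$ be the smallest field of characteristic $p$ with at least $s_1\lambda$ elements, and let $k$ be the compositum of $k_0$ and $k_1$. Then
\begin{align*}
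 |k_0|\leq ps_1\lambda,\quad s=[k:k_0]\leq s_1,\quad [k:\F_q]\leq s_1\log_2|k_0|.
\end{align*}
Since $|k|\geq16g^2$, the Hasse--Weil bound gives $\#X(k)\geq|k|/2$. All the conditions \eqref{eq-assume} therefore hold for $X$ over $k$. Moreover, $\log(2ps_1m)=O(\Lambda)$, so \eqref{eq-parameters} implies that
\begin{align*}
 |k_0|^m\leq(ps_1m)^md^m\leq(2ps_1m)^m\lambda N\leq Ne^{O(\Delta)}.
\end{align*}
Each of $p$, $s$, $\lambda$, $\log N$ and $[k:\F_q]$ is at most $e^{O(\Delta)}$. By \eqref{eq-T},
\begin{equation}\label{eq-T-bound}
 T\leq Ne^{O(\Delta)}.
\end{equation}

Next we construct a circuit over $k$. Enlarge $\{P_1,\ldots,P_n\}$ to a block $S_0$, and let $Z$ be a disjoint union of $5\lambda^2$ blocks that do not meet $S_0$. Then
\begin{align*}
 \deg(G+Z)\geq4\lambda^2N,\quad \ell(G+Z)\leq6\lambda^2N.
\end{align*}
By Proposition~\ref{prop-cover}, $L(G+Z)$ is a sum of $r\leq6\lambda^2+2$ boxes whose variables are regular on $Z\cup S_0$. This gives a surjective linear map
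\begin{align*}
 \mathcal P^r\longrightarrow L(G+Z),\quad(\Phi_1,\ldots,\Phi_r)\longmapsto f.
\end{align*}
By Lemma~\ref{lem-eval}, the values $f[Z\cup S_0]$ relative to $G+Z$ are computed from $(\Phi_1,\ldots,\Phi_r)$ at cost $O(\lambda^2T)$.

For each of the blocks $Y$ that make up $Z$, let $F_Y$ be the map of Proposition~\ref{prop-poles}. Define
\begin{equation}\label{eq-projection}
 \Pi f=f-\sum_{Y}F_Y(f[Y]).
\end{equation}
Relative to $G+Z$, the function $F_Y(f[Y])$ has the same values as $f$ on $Y$ and has value zero on the rest of $Z$. Hence $\Pi f\in L(G)$. If $f\in L(G)$, then $f[Z]=0$ and $\Pi f=f$. Thus $\Pi$ maps $L(G+Z)$ onto $L(G)$.

At $P_1,\ldots,P_n$, values relative to $G+Z$ are ordinary values. Consequently, the linear map
\begin{equation}\label{eq-circuit}
 (\Phi_1,\ldots,\Phi_r)\longmapsto\big((\Pi f)(P_1),\ldots,(\Pi f)(P_n)\big)
\end{equation}
has cost $O(p\lambda^3T\log(\lambda N))$. Riemann--Roch spaces commute with extension of the constant field, so its image is $C(D,G)\otimes_{\F_q}k$.

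To descend to $\F_q$, fix an $\F_q$-basis of $k$ and write every quantity in the circuit in this basis. Each step over $k$ becomes $O([k:\F_q]^2)$ steps over $\F_q$. Keep only the first coordinate of each output. The result is a circuit over $\F_q$ whose image is exactly $C(D,G)$. By \eqref{eq-T-bound}, its size is at most $Ne^{O(\Delta)}$. Choose $\dim C(D,G)$ columns of its matrix that form a basis of the code, and set all the other inputs to zero. We obtain an encoder satisfying \eqref{eq-main}.

Finally, we verify that the construction takes expected polynomial time. Since $\Delta\leq\log N$, the circuit has size $N^{O(1)}$, and $p$, $\lambda$ and $[k:\F_q]$ are $N^{O(1)}$. In Proposition~\ref{prop-poles} we have $p^j\leq2p\lambda N$, and we may take $\omega_0=dx$ for a separating coordinate $x$ of the plane model. All the divisors that occur then have polynomial height.

The auxiliary rational points are found by splitting the fibers of $x$ over random elements of $k$. We never have to avoid more than $20p\lambda^2N$ points, whereas $\#X(k)\geq|k|/2\geq60p\lambda^2N$. Each new point is therefore found after an expected polynomial number of trials. The element $\tau$ of Lemma~\ref{lem-box} is given explicitly in its proof, and every use of \eqref{eq-RR} amounts to solving a linear system. In Proposition~\ref{prop-cover}, we start each search with $h=0$, take $h'$ from a basis of $L(A-A_0)$, and try at most $N$ nonzero values of $a$. If no basis element $h'$ is suitable for the chosen $f$, then (b) holds. Each search ends after at most $N$ increases of $r(h)$. The remaining operations are linear algebra and the circuit constructions (F1)--(F3), which take polynomial time.
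\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-syndrome}]
By \cite[Theorem 2.2.8 and Proposition 2.2.10]{Stichtenoth}, the dual of $C(D,G)$ equals $C(D,G')$ for a divisor $G'$ of degree $n+2g-2-\deg G$. This degree is at least $2g-1$, so Theorem~\ref{thm-main} applies to the dual code. The transpose of the matrix of its encoder is a parity-check matrix for $C(D,G)$, and (F2) bounds its cost.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-Ihara}]
Take a sequence of curves with $g\to\infty$ and $\#X(\F_q)/g\to A(q)$. On each curve choose a rational point $P_0$, let $D$ be the sum of the other $n$ rational points, and put
\begin{align*}
 G=(\lfloor Rn\rfloor+g-1)P_0.
\end{align*}
The assumption on $R$ implies \eqref{eq-range} for all large $g$. The code $C(D,G)$ then has dimension $\lfloor Rn\rfloor$ and minimum distance at least $n-Rn-g$, which gives \eqref{eq-TVZ}. The circuits are supplied by Theorem~\ref{thm-main} and Corollary~\ref{cor-syndrome}.
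\end{proof}

\begin{rem}
The two restrictions mentioned in the introduction can be traced in the proof. The hypothesis $\deg G\geq2g-1$ says that $E=G-W$ has positive degree, which is what makes $p^jE$ large enough for Lemma~\ref{lem-interp}. The characteristic has to be small because Lemma~\ref{lem-eval} uses a small subfield and Proposition~\ref{prop-Cartier} uses a number of points proportional to $p$. We do not know whether either restriction can be removed.
\end{rem}

\end{document}
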